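\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Ib}{\mathcal I_b}

\begin{document}

\title[Stability and regularity for flat geodesic flows]
{Stability and optimal regularity for the cohomological equation on flat surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the cohomological equation for the geodesic flow of a closed flat surface with an irrational cone angle, with a loss of one derivative and with no Diophantine condition. One explicit family of invariant distributions is a complete set of obstructions in every Sobolev class, and every integrable solution with smooth data is smooth. The loss and the integrability assumption are optimal whenever there is a regular closed geodesic. When all cone angles are rational and the holonomy is not, the flow is stable if and only if the holonomy is Diophantine.
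\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we determine which closed flat surfaces with non-rational holonomy have a stable geodesic flow, in the sense of A.~Katok \cite{Ka}. Forni and Moll \cite{FM}, building on Forni's work on translation flows \cite{F97}, proved stability under a Diophantine condition on the holonomy, with a loss of derivatives that depends on the Diophantine exponent. We show that a single irrational cone angle makes this condition unnecessary and reduces the loss to one derivative. If there is no such angle, the condition turns out to be necessary. We also prove a regularity theorem in the spirit of Liv\v{s}ic \cite{Li}: integrable solutions of the cohomological equation with smooth data are smooth.

\smallskip
Let $S$ be a closed connected oriented surface, and let $R$ be a flat metric on $S$ with a finite set $\Sigma$ of cone points. We write the angle at $p\in\Sigma$ as $2\pi\beta_p$, and we call $p$ \emph{irrational} if $\beta_p\notin\Q$. On $M=T_1(S\setminus\Sigma)$ we have the generator $X$ of the geodesic flow $\phi_s$, the orthogonal horizontal vector field $Y$, and the generator $\Theta$ of the rotations of the fibers. They satisfy
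\begin{equation}\label{eq:comm}
[X,Y]=0,\qquad [\Theta,X]=Y,\qquad [\Theta,Y]=-X,
\end{equation}
and they preserve the Liouville volume. Almost every orbit of $X$ is defined for all times.

\begin{definition}\label{def:dioph}
Let $2\pi\theta_1,\dots,2\pi\theta_\ell$ be the holonomy angles of a set of generators of $\pi_1(S\setminus\Sigma)$, and put
\[
d_n=\dist(n\theta_1,\Z)+\dots+\dist(n\theta_\ell,\Z).
\]
The holonomy is \emph{non-rational} if $d_n>0$ for all $n\neq0$. It is \emph{Diophantine of exponent $\gamma>0$} if there is $c>0$ such that $d_n\ge c|n|^{-\gamma}$ for all $n\neq0$.
\end{definition}

These conditions do not depend on the generators. A surface with an irrational cone point has non-rational holonomy.

For an integer $t\ge0$, let $H^t(M)$ be the space of functions whose weak derivatives $X^aY^b\Theta^cf$ on the open manifold $M$, with $a+b+c\le t$, are square integrable. Its norm is $\|\cdot\|_t$ and its dual is $H^{-t}(M)$. The \emph{smooth} functions are the elements of $H^\infty(M)=\bigcap_tH^t(M)$, and the \emph{distributions} are the elements of $\bigcup_tH^{-t}(M)$. (In \cite{FM} Sobolev spaces are defined by completion. Our a priori estimates hold in the possibly larger spaces defined by weak derivatives, so they also apply there.) For $U\in H^{-t}(M)$, the equation $XU=F$ means that $U(Xv)=-F(v)$ for all $v\in H^{t+1}(M)$, and $U$ is \emph{invariant} if $XU=0$. A measurable function $u$ is a \emph{solution} of $Xu=f$ if, for every $T\in\R$,
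\begin{equation}\label{eq:solution}
u\circ\phi_T-u=\int_0^Tf\circ\phi_s\,ds\quad\text{almost everywhere}.
\end{equation}
The flow is \emph{stable} if there is a smooth solution for every smooth $f$ in the kernel of all invariant distributions.

The main theorem of Forni and Moll \cite[Theorem 1.6]{FM} assumes that the holonomy is Diophantine of exponent $\gamma$. It gives distributional solutions for data of zero average, and Sobolev solutions for data in the kernel of all invariant distributions of the corresponding order. The loss is more than one horizontal derivative together with more than $2\gamma+3/2$ derivatives along the fibers \cite[Theorems 5.3 and 5.4]{FM}.

We will need only the space $\Ib$ of those invariant distributions whose Fourier components along the fibers form a bounded sequence in $L^2(M)$. They have order zero in the horizontal directions and order $1/2+\epsilon$ along the fibers, for every $\epsilon>0$. Our main result is the following.

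\begin{theorem}\label{thm:main}
Suppose that $(S,R)$ has an irrational cone point, and let $t\ge1$ be an integer.
\begin{enumerate}
\item If $F\in H^{-(t-1)}(M)$ vanishes on constants, then $XU=F$ has a solution with $\|U\|_{-t}\le C_t\|F\|_{-(t-1)}$.
\item For $f\in H^t(M)$ the following are equivalent:
\begin{enumerate}
\item[(a)] $D(f)=0$ for all $D\in\Ib$;
\item[(b)] the equation $Xu=f$ has a solution in $L^2(M)$;
\item[(c)] the equation $Xu=f$ has a solution in $H^{t-1}(M)$.
\end{enumerate}
In that case the solution of zero average is unique, and
\[
\|u\|_{t-1}+\|Yu\|_{t-1}\le C_t\|f\|_t .
\]
\item If $t\ge3$ and $f\in H^t(M)$, then every measurable solution such that
\begin{equation}\label{eq:tail}
\lim_{\lambda\to\infty}\lambda\,\vol\{|u|>\lambda\}=0,
\end{equation}
and in particular every integrable solution, belongs to $H^{t-1}(M)$.
\item The space $\Ib$ is infinite dimensional, and condition \textup{(a)} reduces to the vanishing at $f$ of a countable family of explicit elements of $\Ib$, given in Theorem~\ref{thm:inv}.
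\end{enumerate}
\end{theorem}

The theorem applies to the double of every polygon with an angle that is an irrational multiple of $\pi$. Note that the obstructions do not depend on $t$. This differs from the case of a translation flow in a typical direction, where their number grows with the required regularity \cite{F97}.

The remaining surfaces with non-rational holonomy behave as follows.

\begin{theorem}\label{thm:rational}
Suppose that the holonomy is non-rational and that no cone point is irrational.
\begin{enumerate}
\item If the holonomy is Diophantine of exponent $\gamma\ne1/2$, and
\[
\kappa=\max\{1,\gamma+1/2\},
\]
then the conclusions of Theorem~\ref{thm:main} hold for all integers $t\ge\kappa$, with $t-1$ replaced by $\lfloor t-\kappa\rfloor$.
\item If the holonomy is not Diophantine of any exponent, then there is a smooth function of zero average for which there is no distributional solution. There is also a smooth function in the kernel of all invariant distributions for which there is no integrable solution.
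\end{enumerate}
\end{theorem}

The restriction $\gamma\neq1/2$ is harmless, since the exponent can always be increased. The second case occurs, for example, for the double of a square table with a square obstacle rotated by $\pi$ times a Liouville number. The two theorems give a complete criterion.

\begin{corollary}\label{cor:stable}
The geodesic flow of a flat surface with non-rational holonomy is stable if and only if there is an irrational cone point or the holonomy is Diophantine.
\end{corollary}

Neither the loss of one derivative nor condition \eqref{eq:tail} can be improved.

\begin{theorem}\label{thm:sharp}
Suppose that the holonomy is non-rational and that there is a closed geodesic in $S\setminus\Sigma$.
\begin{enumerate}
\item For every integer $t\ge1$ there is $f\in H^t(M)$ for which there is a solution in $H^{t-1}(M)$, but no solution has $s$ square integrable derivatives along the fibers, for any real $s>t-1$.
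\item There is $f\in C_c^\infty(M)$ for which there is a measurable solution with $\vol\{|u|>\lambda\}=O(1/\lambda)$, but no integrable solution.
\end{enumerate}
\end{theorem}

The double of an acute triangle has such a geodesic, given by the Fagnano orbit. According to a recent preprint of Forni \cite[Theorem 1.2]{F26}, every closed flat surface has one; our proofs do not use this result. We do not determine the exact loss in Theorem~\ref{thm:rational} when the exponent cannot be taken below $1/2$ (see Remark~\ref{rem:gap}).

\smallskip
The case $f=0$ of Theorem~\ref{thm:main} contains the ergodicity of the flow. Ergodicity and weak mixing of the billiard in every irrational triangle were proved in two recent preprints of OpenAI \cite{O1,O2}. Earlier results concerned generic polygons \cite{KMS,CF} and polygons very well approximated by rational ones \cite{Vo}. Our regularity theorem is built on the method of \cite{O1,O2}, which smooths horizontally at scale $\epsilon$, discards the orbit segments of length about $1/\epsilon$ that come close to $\Sigma$, and tests against a tail of the Fourier series. Those papers treat bounded solutions of $XW=iaW$ with $a$ constant. We allow a variable coefficient $a$ and then let it tend to zero, which gives access to unbounded solutions of $Xu=f$. Along the way we obtain the following statement.

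\begin{corollary}\label{cor:wm}
The geodesic flow of every flat surface with non-rational holonomy is weakly mixing. Hence so is the billiard flow in every polygon whose double has non-rational holonomy.
\end{corollary}

We claim little novelty for this corollary: the results of \cite{O1,O2} are stated for triangles, but their analytic part makes no essential use of that restriction.

\section{Structure of the Paper}

The cohomological equation is a recursion for the Fourier components of $u$ along the fibers. As in \cite{FM}, the recursion controls the horizontal derivatives of any solution whose components decay. Two further ingredients are needed. The first recovers $u$ from its horizontal derivatives without small divisors, by integrating the equation along the rays that leave an irrational cone point (Theorem~\ref{thm:cone}). The second shows that the required decay is automatic for solutions in $L^2$ (Theorem~\ref{thm:livsic}). It can therefore be applied again to $Yu$, $Y^2u$, and so on, and no new obstruction appears.

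In section~\ref{sec:analysis} we set up the Fourier analysis and estimate formal solutions. Section~\ref{sec:horizontal} contains Poincar\'e inequalities for the horizontal foliation, and the estimate at an irrational cone point. In section~\ref{sec:regularity} we prove the regularity theorem and Corollary~\ref{cor:wm}. In section~\ref{sec:CE} we construct the solutions (subsection~\ref{ssec:solutions}), describe the obstructions (subsection~\ref{ssec:inv}) and give the counterexamples (subsection~\ref{ssec:examples}).

From now on the holonomy is non-rational. Constants may depend on $(S,R)$, on $\gamma$ and on Sobolev exponents, but not on Fourier indices.

\section{Analysis on Flat Surfaces}\label{sec:analysis}

\subsection{Fourier components and Sobolev norms}

We denote by $\|\cdot\|$ and $\ip{\cdot}{\cdot}$ the norm and the inner product of $L^2(M)$, linear in the first variable. Let $E_n=\{w\in L^2(M):\Theta w=inw\}$, so that $L^2(M)=\bigoplus_{n\in\Z}E_n$. We write $w_n=\pi_nw$ for the $n$-th Fourier component of $w\in L^1(M)$ along the fibers, and we put
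\[
|w|_{0,s}^2=\sum_n(1+n^2)^s\|w_n\|^2\quad(s\in\R),\qquad |w|_*=\sum_n\|w_n\|.
\]
Thus $|w|_*\le C_s|w|_{0,s}$ for $s>1/2$. By \eqref{eq:comm}, for $t\ge1$ we have an equivalence of norms
\begin{equation}\label{eq:norms}
\|w\|_t\asymp|w|_{0,t}+\|Xw\|_{t-1}+\|Yw\|_{t-1}.
\end{equation}
A geodesic triangulation of $S$ cuts $M$ into finitely many products of a Euclidean triangle and a circle. On each of them $H^t(M)$ restricts to the usual Sobolev space. In particular $H^2(M)\subset L^\infty(M)$.

For integrable $u$ and $f$, condition \eqref{eq:solution} is equivalent to the weak equation $Xu=f$ on $M$. Indeed, almost every orbit segment is covered by finitely many flow boxes, and both conditions say that $u$ has a representative which is absolutely continuous along almost every orbit, with derivative $f$. We use the product and chain rules for $X$ in this form.

\subsection{Cauchy--Riemann operators}

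Put $\nabla w=(Xw,Yw)$ and $\partial^\pm=X\pm iY$, and let
\[
H^{1,0}(M)=\{w\in L^2(M):\nabla w\in L^2\},\qquad E_n^1=E_n\cap H^{1,0}(M).
\]
By \eqref{eq:comm} the operators $\partial^\pm$ commute and map $E_n^1$ into $E_{n\mp1}$. In a flat chart $(x_1,x_2,\theta)$ we have $|\nabla w|^2=|\partial_{x_1}w|^2+|\partial_{x_2}w|^2$, and so $\|\nabla w\|^2=\sum_n\|\nabla w_n\|^2$. The next identity is \cite[Lemma 3.3]{FM}, the flat case of an identity of Guillemin and Kazhdan \cite{GK}.

\begin{lemma}\label{lem:CR}
The space $C_c^\infty(M)$ is dense in $H^{1,0}(M)$. The operators $X$ and $Y$ are skew-symmetric on $H^{1,0}(M)$, and for $v,w\in H^{1,0}(M)$,
\[
\ip{\partial^+v}{\partial^+w}=\ip{\partial^-v}{\partial^-w}=\ip{\nabla v}{\nabla w}.
\]
\end{lemma}

\begin{proof}
Truncation of the real and imaginary parts shows that bounded functions are dense. There are logarithmic cut-off functions $0\le\zeta_k\le1$ on $S$, vanishing near $\Sigma$, such that $\zeta_k\to1$ and $\|\nabla\zeta_k\|\to0$. For bounded $w$ we have $\zeta_kw\to w$ in $H^{1,0}(M)$, and $\zeta_kw$ can be mollified in flat charts. For functions in $C_c^\infty(M)$ the other statements follow by integration by parts, since $[X,Y]=0$.
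\end{proof}

\subsection{Formal solutions}

\begin{definition}
A \emph{formal solution} for $f\in L^2(M)$ is a sequence of functions $u_n\in E_n^1$ such that
\begin{equation}\label{eq:recursion}
\partial^+u_{n+1}+\partial^-u_{n-1}=2f_n\quad\text{for all }n\in\Z.
\end{equation}
It is \emph{decaying} if $\|\nabla u_n\|\to0$ as $|n|\to\infty$.
\end{definition}

The components of a solution in $H^{1,0}(M)$ form a decaying formal solution. The following lemma sharpens \cite[Lemma 5.1]{FM} by means of Hardy's inequality.

\begin{lemma}\label{lem:hardy}
Let $(u_n)$ be a decaying formal solution for $f$, and put $\Lambda_k=\sum_{|m|>k}\|f_m\|$. Then $\|\nabla u_n\|\le2\Lambda_{|n|}$ for all $n$, and for $s>1/2$,
\begin{equation}\label{eq:hardy}
\sum_{k\ge0}(1+k)^{2s-2}\Lambda_k^2\le C_s|f|_{0,s}^2 .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:CR} and \eqref{eq:recursion}, we have $\|\nabla u_n\|\le2\|f_{n\pm1}\|+\|\nabla u_{n\pm2}\|$ for both signs. Iterating with the sign of $n$ gives the first bound. For the second, fix $1<\sigma<2s$. By the Cauchy--Schwarz inequality,
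\[
\Lambda_k^2\le C(1+k)^{1-\sigma}\sum_{|m|>k}|m|^\sigma\|f_m\|^2 ,
\]
and $\sum_{0\le k<|m|}(1+k)^{2s-1-\sigma}\le C|m|^{2s-\sigma}$.
\end{proof}

\section{The horizontal foliation}\label{sec:horizontal}

In this section we estimate a function in terms of its derivatives along the foliation tangent to $X$ and $Y$.

\subsection{Poincar\'e inequalities}

Part (3) of the next lemma is the eigenvalue bound of \cite[Theorem 4.3]{FM}, for which we give a direct proof.

\begin{lemma}\label{lem:poincare}
Let $w\in E_n^1$.
\begin{enumerate}
\item If $n=0$ and $w$ has zero average, then $\|w\|\le C\|\nabla w\|$.
\item If $\Omega\subset S\setminus\Sigma$ is open and non-empty, then
$\|w\|\le C_\Omega(\|\nabla w\|+\|1_\Omega w\|)$.
\item We have $d_n\|w\|\le C\|\nabla w\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The surface $S$ is a finite union of Euclidean triangles, connected through their sides. It therefore satisfies the Poincar\'e inequality, which is (1). For any $n$, the modulus $|w|$ is a function on $S$ and $|\nabla|w||\le|\nabla w|$. Applying (1) to $|w|$ minus its average gives (2).

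Represent the $j$-th generator by an immersed loop, and thicken it to an immersed annulus foliated by nearby loops. Let $\Omega_j$ be its image. Along the horizontal lift of almost every such loop, $w$ becomes a function $h\in H^1(0,1)$ with $h(1)=e^{2\pi in\theta_j}h(0)$. Expanding $e^{-2\pi in\theta_js}h(s)$ in Fourier series gives
\[
\int_0^1|h'|^2\ge4\pi^2\dist(n\theta_j,\Z)^2\int_0^1|h|^2.
\]
Integration over the family of loops yields $\dist(n\theta_j,\Z)\|1_{\Omega_j}w\|\le C\|\nabla w\|$. We apply (2) and sum over $j$.
\end{proof}

In particular $\|\nabla w\|$ is equivalent to the norm of $H^{1,0}(M)$ on each $E_n^1$, modulo constants if $n=0$. Hence $\partial^\pm E_n^1$ is closed. By Lemma~\ref{lem:hardy}, a decaying formal solution is unique up to an additive constant.

In the Diophantine case we use that $d_n$ is rarely small.

\begin{lemma}\label{lem:count}
Suppose that the holonomy is Diophantine of exponent $\gamma\neq1/2$, and let $\kappa=\max\{1,\gamma+1/2\}$. Then $\sum_{0<|n|\le N}d_n^{-2}\le CN^{2\kappa-1}$.
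\end{lemma}

\begin{proof}
Since $d_{n-m}\le d_n+d_m$, distinct elements of the set $\{n:d_n\le\eta\}$ differ by at least $(c/2\eta)^{1/\gamma}$. This set contains $0$, so it has at most $CN\eta^{1/\gamma}$ elements with $0<|n|\le N$. The sum is therefore at most $CN\sum\eta^{1/\gamma-2}$, where $\eta$ runs over the powers of $2$ between $cN^{-\gamma}$ and a constant. This is $O(N)$ if $\gamma<1/2$, and $O(N^{2\gamma})$ if $\gamma>1/2$.
\end{proof}

\subsection{Irrational cone points}

The following estimate replaces the Diophantine condition.

\begin{theorem}\label{thm:cone}
Suppose that $(S,R)$ has an irrational cone point. Let $(u_n)$ be a formal solution for $f\in H^1(M)$ with $\mathcal E:=\sum_n\|\nabla u_n\|^2<\infty$. Then
\[
\sum_{n\ne0}\|u_n\|^2\le C\big(\mathcal E+\|f\|_1^2\big).
\]
\end{theorem}

\begin{proof}
Let $\Omega$ be a small punctured disk around a cone point of angle $2\pi\beta$ with $\beta\notin\Q$. We use polar coordinates $0<r<r_0\le1$ and $\psi\in\R/2\pi\beta\Z$, and we let $\varphi$ be the angle from $\partial_r$ to the unit tangent vector. The volume is $r\,dr\,d\psi\,d\varphi$, we have $\Theta=\partial_\varphi$, and
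\[
X=\cos\varphi\,\partial_r+\frac{\sin\varphi}{r}(\partial_\psi-\partial_\varphi),\qquad
Y=-\sin\varphi\,\partial_r+\frac{\cos\varphi}{r}(\partial_\psi-\partial_\varphi).
\]
Write $u_n=\sum_{k\in\Z}u_{n,k}(r)e^{i(k\psi/\beta+n\varphi)}$, and similarly for $f_n$. Put
\[
\nu_{n,k}=\frac k\beta-n,\qquad A_k(r)^2=\sum_n\nu_{n,k}^2|u_{n,k}(r)|^2 .
\]
By Parseval's identity,
\begin{equation}\label{eq:cone-energy}
\sum_{n,k}\int_0^{r_0}|u_{n,k}'|^2\,r\,dr+\sum_k\int_0^{r_0}A_k^2\,\frac{dr}r\le C\mathcal E ,
\end{equation}
and the recursion \eqref{eq:recursion} becomes
\begin{equation}\label{eq:cone-rec}
2f_{n,k}=u_{n-1,k}'+u_{n+1,k}'+\frac{\nu_{n-1,k}u_{n-1,k}-\nu_{n+1,k}u_{n+1,k}}{r}.
\end{equation}

We first bound the numbers $I_k=\int_0^{r_0}\sum_n|f_{n,k}|\,dr$. With $b_n=1+n^2$, the Cauchy--Schwarz inequality gives
\[
I_k^2\le\Big(\sum_n\int_0^{r_0}(b_nr)^{-3/4}dr\Big)\sum_n\int_0^{r_0}(b_nr)^{3/4}|f_{n,k}|^2dr .
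\]
The first factor is finite, and $(b_nr)^{3/4}\le1+b_nr$. Moreover
\[
\int_0^{r_0}|h|^2dr\le C\int_0^{r_0}(|h|^2+|h'|^2)\,r\,dr ,
\]
because $|h(r)-h(r')|^2\le|\log(r/r')|\int_0^{r_0}|h'|^2r\,dr$. It follows that
\begin{equation}\label{eq:Ik}
\sum_kI_k^2\le C\|f\|_1^2 .
\end{equation}

Fix $k\ne0$. Since $\beta$ is irrational, none of the numbers $\nu_{n,k}$ vanishes, and $\sum_n\nu_{n,k}^{-2}<\infty$. By \eqref{eq:cone-energy} and the Cauchy--Schwarz inequality, the series
\[
\Phi_k=\sum_nu_{n,k}
\]
converges almost everywhere and in $L^2(dr/r)$. Now sum \eqref{eq:cone-rec} over $|n|\le K$. The difference $\sum_{|n|\le K}(f_{n,k}-u_{n,k}')$ telescopes to a combination, with bounded coefficients, of the functions $u_{n,k}'$ and $\nu_{n,k}u_{n,k}/r$ with $|n|\in\{K,K+1\}$. These tend to zero in $L^2(r\,dr)$ by \eqref{eq:cone-energy}. Therefore
\[
\Phi_k'=\sum_nf_{n,k}\in L^1(0,r_0).
\]
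Thus $\Phi_k$ has a limit at $r=0$. The limit is zero because $\Phi_k\in L^2(dr/r)$, and we conclude that $|\Phi_k|\le I_k$. The possibly large size of $\sum_n\nu_{n,k}^{-2}$ does not enter this bound.

Let $n_k$ be the integer nearest to $k/\beta$. For $n\ne n_k$ we have $|\nu_{n,k}|\ge1/2$, and $\sum_{n\neq n_k}\nu_{n,k}^{-2}$ is bounded by an absolute constant. Hence
\[
\sum_{n\ne n_k}|u_{n,k}|^2\le4A_k^2,\qquad
|u_{n_k,k}|\le|\Phi_k|+\sum_{n\ne n_k}|u_{n,k}|\le I_k+CA_k .
\]
For $k=0$ we have $\sum_{n\ne0}|u_{n,0}|^2\le A_0^2$. Integrating in $r$ and using \eqref{eq:cone-energy} and \eqref{eq:Ik}, we obtain
\[
\sum_{n\ne0}\|1_\Omega u_n\|^2\le C(\mathcal E+\|f\|_1^2).
\]
The theorem follows from Lemma~\ref{lem:poincare}(2).
\end{proof}

\section{Regularity of measurable solutions}\label{sec:regularity}

If $f$ and $u$ are real and $Xu=f$, then $W=e^{i\sigma u}$ is a bounded solution of the twisted equation $XW=i\sigma fW$. We prove an exact energy identity for such solutions and then let $\sigma$ tend to zero.

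\subsection{An energy identity}

Let $a\in H^1(M)$ be real valued. For $N\in\Z$ put
\[
X_a=X-ia,\qquad P_N=\sum_{n>N}\pi_n .
\]
The supremum of $|a|$ over the fibers belongs to $L^2(S)$, so $aP_Nw\in L^2(M)$ for every bounded $w$.

\begin{lemma}\label{lem:commutator}
For $w\in L^\infty(M)$ we have
\[
\big|[P_N,a]w\big|_*\le C\|a\|_1\|w\|_{L^\infty},
\]
with $C$ independent of $N$. If the functions $w^k$ are uniformly bounded and converge to $w$ in measure, then $|[P_N,a](w^k-w)|_*\to0$.
\end{lemma}

\begin{proof}
The component $a_0$ commutes with $P_N$. For $j\geq 0$ let
\[
a^{(j)}=\sum_{2^j\le|m|<2^{j+1}}a_m,\qquad \tilde w=\sum_{|n-N|\le2^{j+1}}w_n .
\]
Then $[P_N,a^{(j)}]w=[P_N,a^{(j)}]\tilde w$, and this function has $O(2^j)$ non-zero components. By the logarithmic bound for the $L^1$ norm of the Dirichlet kernel, both $\tilde w$ and $P_N\tilde w$ are bounded by $C(j+1)\|w\|_{L^\infty}$. Hence
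\[
\big|[P_N,a^{(j)}]w\big|_*\le C2^{j/2}(j+1)\|a^{(j)}\|\,\|w\|_{L^\infty}
\le C(j+1)2^{-j/2}\|a\|_1\|w\|_{L^\infty},
\]
and we sum over $j$. The last statement holds for each $a^{(j)}$ by dominated convergence, and the series in $j$ converges uniformly in $k$.
\end{proof}

If all the components of $w$ belong to $H^{1,0}(M)$, we put
\[
\mu(w)=\sup_n\|\nabla w_n\|,\qquad (Yw)_n=\frac{1}{2i}(\partial^+w_{n+1}-\partial^-w_{n-1}).
\]
When $\mu(w)$ and $|h|_*$ are finite we define $\ip{Yw}{h}=\sum_n\ip{(Yw)_n}{h_n}$, so that $|\ip{Yw}{h}|\le\mu(w)|h|_*$. The relations
\begin{equation}\label{eq:shift}
P_N\partial^\pm=\partial^\pm P_{N\pm1}
\end{equation}
show that
\[
L_Nw:=[Y,P_N]w=\frac1{2i}(\partial^+w_{N+1}+\partial^-w_N).
\]
The operator $L_N$ is symmetric and takes values in $E_N\oplus E_{N+1}$. For bounded $v,w$ with $\mu(v),\mu(w)<\infty$ we define
\begin{align*}
Q_N(v,w)&=\ip{\nabla v_N}{\nabla w_N}+\ip{\nabla v_{N+1}}{\nabla w_{N+1}},\\
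\mathcal R_N(v,w)&=\ip{(Ya)v}{P_Nw}-\ip{Yv}{[P_N,a]w}+\ip{av}{L_Nw}.
\end{align*}
Note that $\|L_Nw\|=\frac12Q_N(w,w)^{1/2}\le\mu(w)$. The next lemma is a variant of the commutator formula of Pestov and Uhlmann \cite{PU}.

\begin{lemma}\label{lem:green}
Suppose that $v$ and its derivatives of order at most two along $X$ and $Y$ are bounded. Let $w$ be bounded, with $Xw\in L^2(M)$ and $\mu(w)<\infty$. Then
\[
Q_N(v,w)=-2i\ip{YP_NX_av}{w}-2i\ip{P_NYv}{X_aw}+2\mathcal R_N(v,w).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:shift},
\[
2i(XP_NY-YP_NX)=\partial^-P_N\partial^+-\partial^+P_N\partial^-=-\partial^+\partial^-(\pi_N+\pi_{N+1}).
\]
We apply this identity to $v$, pair with $w$, and integrate by parts using Lemma~\ref{lem:CR}:
\[
Q_N(v,w)=-2i\ip{YP_NXv}{w}-2i\ip{P_NYv}{Xw}.
\]
Substituting $X=X_a+ia$ produces the first two terms of the statement, and in addition twice the quantity $\ip{YP_N(av)}{w}-\ip{P_NYv}{aw}$. We have
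\[
YP_N(av)=P_N((Ya)v)+P_N(aYv)+L_N(av)
\]
and
\[
\ip{P_N(aYv)}{w}-\ip{P_NYv}{aw}=-\ip{Yv}{[P_N,a]w}.
\]
Hence that quantity equals $\mathcal R_N(v,w)$.
\end{proof}

\subsection{Bounded solutions of the twisted equation}

The next theorem says that the identity of Lemma~\ref{lem:green} remains true when both functions are merely bounded solutions. For constant $a$, and in a different form, this is the main step of \cite{O1,O2}.

\begin{theorem}\label{thm:twisted}
Let $a\in H^1(M)$ be real valued, and let $W\in L^\infty(M)$ satisfy $XW=iaW$. Then every component $W_n$ belongs to $H^{1,0}(M)$, we have $\mu(W)<\infty$, and
\begin{equation}\label{eq:energy}
Q_N(W,W)=2\mathcal R_N(W,W)\quad\text{for all }N\in\Z.
\end{equation}
\end{theorem}

\begin{proof}
We may assume that $|W|\le1$. In this proof constants may depend on $a$, but not on $N$ or on the small parameter $\epsilon$.

\smallskip
\emph{Step 1: smoothing.}
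For $y\in\R^2$ let $\tau_y$ be the time-one map of $y_1X+y_2Y$. It is defined almost everywhere, it preserves the volume, and its inverse is $\tau_{-y}$. By Lemma~\ref{lem:CR},
\begin{equation}\label{eq:translation}
\|a\circ\tau_y-a\|\le|y|\,\|\nabla a\|.
\end{equation}
Fix a smooth radial function $\rho\ge0$ of integral one, supported in the unit disk. For $h\in L^2(M)$ and $j=1,2$, put
\[
J_\epsilon h=\int\rho(y)\,h\circ\tau_{\epsilon y}\,dy,\qquad
G_\epsilon^jh=-\int\partial_j\rho(y)\,h\circ\tau_{\epsilon y}\,dy .
\]
These operators are bounded on $L^2(M)$ uniformly in $\epsilon$. The operator $J_\epsilon$ commutes with $P_N$ because $\rho$ is radial, and $G_\epsilon^j$ is skew-adjoint because $\partial_j\rho$ is odd. For each $h\in L^2(M)$ we have $J_\epsilon h\to h$ and $G^j_\epsilon h\to0$ in $L^2(M)$ as $\epsilon\to0$, as one checks first for $h\in C_c^\infty(M)$.

Let $\Omega_r\subset M$ be the set of vectors based at distance less than $r$ from $\Sigma$. Outside the closure of $\Omega_\epsilon$, the operator $J_\epsilon$ is a Euclidean convolution at fixed direction in developed charts. If $h$ vanishes on $\Omega_{3\epsilon}$, then $J_\epsilon h$ and $G^j_\epsilon h$ vanish on $\Omega_{2\epsilon}$. For such $h$ we therefore have, on all of $M$,
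\begin{equation}\label{eq:smoothing}
XJ_\epsilon h=\epsilon^{-1}G^1_\epsilon h,\qquad YJ_\epsilon h=\epsilon^{-1}G^2_\epsilon h .
\end{equation}
In addition $XJ_\epsilon h=J_\epsilon Xh$ if $Xh\in L^2(M)$, and all horizontal derivatives of $J_\epsilon h$ are bounded if $h$ is bounded.

\smallskip
\emph{Step 2: a cut-off that varies slowly along orbits.}
Put
\[
\delta=\epsilon+\|G^2_\epsilon W\|,\qquad T=\delta/\epsilon\ge1 ,
\]
so that $\delta\to0$ as $\epsilon\to0$. Define the measurable function
\[
\chi(z)=\min\Big\{1,\ \frac1T\inf\{|s|:\phi_s(z)\in\Omega_{3\epsilon}\}\Big\}.
\]
It vanishes on $\Omega_{3\epsilon}$ and is Lipschitz along orbits, with $|X\chi|\le T^{-1}1_{\{\chi<1\}}$ almost everywhere. If $\chi(z)<1$, then the orbit of $z$ spends time at least $2\epsilon$ in $\Omega_{4\epsilon}$ during the interval $[-T-\epsilon,T+\epsilon]$. Since $\vol\Omega_{4\epsilon}\le C\epsilon^2$, Fubini's theorem gives $\vol\{\chi<1\}\le C\epsilon T=C\delta$. Hence
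\begin{equation}\label{eq:chi}
\|1-\chi\|\le C\delta^{1/2},\qquad \|X\chi\|\le C\epsilon\,\delta^{-1/2}.
\end{equation}

Let $h=\chi W$ and $v=J_\epsilon h$. Then $|v|\le1$, and $v\to W$ in $L^2(M)$ as $\epsilon\to0$. By \eqref{eq:smoothing} and \eqref{eq:chi},
\begin{equation}\label{eq:Yv}
\|Yv\|\le\epsilon^{-1}\big(\|G^2_\epsilon W\|+C\|1-\chi\|\big)\le C\epsilon^{-1}\delta^{1/2}.
\end{equation}
Since $Xh=iah+b$ with $b=(X\chi)W$, we have
\[
X_av=J_\epsilon b+ic,
\]
where
\[
c=J_\epsilon(ah)-aJ_\epsilon h=\int\rho(y)(a\circ\tau_{\epsilon y}-a)\,h\circ\tau_{\epsilon y}\,dy .
\]
By \eqref{eq:smoothing},
\[
Yc=-\frac1\epsilon\int\partial_2\rho(y)(a\circ\tau_{\epsilon y}-a)\,h\circ\tau_{\epsilon y}\,dy-(Ya)v,
\]
and similarly for $Xc$. Thus \eqref{eq:translation} and \eqref{eq:chi} give
\begin{equation}\label{eq:errors}
\|b\|\le C\epsilon\,\delta^{-1/2},\qquad\|c\|\le C\epsilon,\qquad\|\nabla c\|\le C .
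\end{equation}

\smallskip
\emph{Step 3: a uniform bound.}
By \eqref{eq:Yv} and \eqref{eq:errors} we have $\|X_av\|\,\|Yv\|\le C$. We apply Lemma~\ref{lem:green} to the pair $(v,v)$, integrate by parts in the first term, and use Lemma~\ref{lem:commutator}:
\[
Q_N(v,v)\le4\|X_av\|\,\|Yv\|+2|\mathcal R_N(v,v)|\le C+C\mu(v).
\]
Since $\mu(v)\le\|\nabla v\|<\infty$, taking the supremum over $N$ gives $\mu(v)\le C$. It follows that $W_n\in H^{1,0}(M)$, that $\mu(W)\le C$, and that $\nabla v_n\to\nabla W_n$ weakly for each $n$.

\smallskip
\emph{Step 4: the limit.}
We can now apply Lemma~\ref{lem:green} to the pair $(v,W)$. Since $X_aW=0$,
\[
Q_N(v,W)=-2i\ip{YP_NJ_\epsilon b}{W}+2\ip{YP_Nc}{W}+2\mathcal R_N(v,W).
\]
The function $P_Nb$ vanishes on $\Omega_{3\epsilon}$. By \eqref{eq:smoothing} and \eqref{eq:errors},
\[
|\ip{YP_NJ_\epsilon b}{W}|=\epsilon^{-1}|\ip{P_Nb}{G^2_\epsilon W}|\le C\delta^{-1/2}\delta\to0 .
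\]
By \eqref{eq:errors}, $P_Nc$ tends to zero in $L^2(M)$ and is bounded in $H^{1,0}(M)$, so $YP_Nc$ tends weakly to zero. By Step 3, $Q_N(v,W)\to Q_N(W,W)$.

It remains to see that $\mathcal R_N(v,W)\to\mathcal R_N(W,W)$. For the first and third terms this follows by dominated convergence. For the second, the components of $Yv$ are uniformly bounded in $L^2(M)$ and converge weakly to those of $YW$, while $|[P_N,a]W|_*<\infty$. This proves \eqref{eq:energy}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wm}]
Let $W$ be bounded with $XW=iaW$, where $a$ is a real constant. Then $\mathcal R_N(W,W)=a\ip{W}{L_NW}$, and \eqref{eq:energy} gives
\[
Q_N(W,W)\le a^2(\|W_N\|^2+\|W_{N+1}\|^2).
\]
Summing over $N$, we find $\|\nabla W\|^2\le a^2\|W\|^2=\|XW\|^2$. So $YW=0$, as in \cite{O2}.

If $a=0$, then $W$ is constant by Lemma~\ref{lem:poincare}. The flow is therefore ergodic, and every eigenfunction is bounded. If $a\ne0$, then $\partial^\pm W=iaW$, and Lemma~\ref{lem:CR} gives $\|W_{n-1}\|=\|W_{n+1}\|$ for all $n$. Hence $W=0$. Finally, the billiard flow in a polygon is a factor of the geodesic flow on its double.
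\end{proof}

\subsection{A Liv\v{s}ic theorem}

\begin{theorem}\label{thm:livsic}
Let $f\in H^1(M)$, and let $u$ be a measurable solution of $Xu=f$. Suppose that $u\in L^2(M)$, or that $Yf$ is bounded and $u$ satisfies \eqref{eq:tail}. Then there is a decaying formal solution for $f$. If $u$ is integrable, its components form such a solution.
\end{theorem}

\begin{proof}
We may assume that $f$ and $u$ are real. For real $\sigma\ne0$ put
\[
W^\sigma=e^{i\sigma u},\qquad V^\sigma=\frac{W^\sigma-1}{i\sigma}.
\]
Then $XW^\sigma=i\sigma fW^\sigma$ and $XV^\sigma=fW^\sigma$. We first claim that
\[
\eta(\sigma):=\|(Yf)(W^\sigma-1)\|\,\|V^\sigma\|\to0\quad\text{as }\sigma\to0 .
\]
If $u\in L^2(M)$, this follows from $|V^\sigma|\le|u|$ and dominated convergence. In the other case $\eta(\sigma)\le\|Yf\|_{L^\infty}\|W^\sigma-1\|^2/|\sigma|$, and by \eqref{eq:tail},
\[
\|W^\sigma-1\|^2\le\int_M\min\{2,|\sigma u|\}^2
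=2\sigma^2\int_0^{2/|\sigma|}\lambda\vol\{|u|>\lambda\}\,d\lambda=o(|\sigma|).
\]

We apply Theorem~\ref{thm:twisted} with $a=\sigma f$, and we drop the superscript $\sigma$ when there is no ambiguity. Let $N\ge0$, so that $P_N1=0$. Substituting $W=1+i\sigma V$ in \eqref{eq:energy} and dividing by $2\sigma^2$ gives
\[
\tfrac12Q_N(V,V)=-i\ip{(Yf)W}{P_NV}-i\ip{YV}{[P_N,f]W}-i\ip{fW}{L_NV}.
\]
In the first term we write $W=1+(W-1)$ and use that
\[
|\ip{Yf}{P_NV}|\le\sum_{n>N}|\ip{f}{YV_n}|\le\mu(V)\sum_{n\ge N}\|f_n\| .
\]
We obtain
\begin{equation}\label{eq:key}
\tfrac12Q_N(V^\sigma,V^\sigma)\le\eta(\sigma)+\mu(V^\sigma)\,\Gamma_N(\sigma)\qquad(N\ge0),
\end{equation}
where
\[
\Gamma_N(\sigma)=\sum_{n\ge N}\|f_n\|+\big|[P_N,f]W^\sigma\big|_*+\|(fW^\sigma)_N\|+\|(fW^\sigma)_{N+1}\| .
\]
By Lemma~\ref{lem:commutator}, $\Gamma_N(\sigma)\le C\|f\|_1$ uniformly in $N$ and $\sigma$. As $\sigma\to0$ we have $W^\sigma\to1$ almost everywhere, and $[P_N,f]1=P_Nf$. So the same lemma gives
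\begin{equation}\label{eq:Gamma}
\lim_{\sigma\to0}\Gamma_N(\sigma)\le3\sum_{n\ge N}\|f_n\| .
\end{equation}

Since $V^{-\sigma}=\overline{V^\sigma}$, we have $\|\nabla V^\sigma_{-n}\|=\|\nabla V^{-\sigma}_n\|$. Thus \eqref{eq:key}, applied to both $\sigma$ and $-\sigma$, controls all the components:
\[
\mu(V^\sigma)^2\le2\eta(\sigma)+C\|f\|_1\,\mu(V^\sigma).
\]
As $\mu(V^\sigma)$ is finite, it stays bounded as $\sigma\to0$. Subtract the average of $V^\sigma$ from $V^\sigma_0$. By Lemma~\ref{lem:poincare} and a diagonal argument, there is a sequence $\sigma\to0$ along which every component converges weakly in $H^{1,0}(M)$ to some $\tilde u_n\in E_n^1$. Since $XV^\sigma=fW^\sigma\to f$ in $L^2(M)$, the sequence $(\tilde u_n)$ is a formal solution for $f$. By \eqref{eq:key}, \eqref{eq:Gamma} and weak lower semicontinuity,
\[
\|\nabla\tilde u_{\pm N}\|^2\le C\|f\|_1\sum_{n\ge N}\|f_n\|\to0\quad\text{as }N\to\infty,
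\]
so this formal solution is decaying. If $u$ is integrable, then $V^\sigma\to u$ in $L^1(M)$. Hence $\tilde u_n=u_n$ for $n\ne0$, and $u_0-\tilde u_0$ is constant.
\end{proof}

\section{The cohomological equation}\label{sec:CE}

\subsection{Distributional and smooth solutions}\label{ssec:solutions}

An element of $\Ib$ is a bounded sequence of functions $D_n\in E_n$ such that
\begin{equation}\label{eq:invariance}
\ip{\partial^+v}{D_{n-1}}+\ip{\partial^-v}{D_{n+1}}=0\quad\text{for all }n\in\Z\text{ and }v\in E_n^1 .
\end{equation}
It acts by $D(f)=\sum_n\ip{f_n}{D_n}$ on all functions with $|f|_*<\infty$, and in particular on $H^1(M)$. The next lemma shows, among other things, that $D(Xv)=0$ for all $v\in H^2(M)$. So $D$ is indeed an invariant distribution.

\begin{lemma}\label{lem:obstruction}
Let $|f|_*<\infty$. There is a decaying formal solution for $f$ if and only if $D(f)=0$ for all $D\in\Ib$.
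\end{lemma}

\begin{proof}
Let $(u_n)$ be a decaying formal solution, and insert \eqref{eq:recursion} in the sum $\sum_{|n|\le K}\ip{f_n}{D_n}$. By \eqref{eq:invariance} all the terms cancel except four, which involve $u_n$ with $|n|\in\{K,K+1\}$. These tend to zero, so $D(f)=0$.

Conversely, consider the Banach space with norm $|\cdot|_*$. Its dual is the space of bounded sequences $D_n\in E_n$. In this duality $\Ib$ is the annihilator of the functions $Xv$, where $v$ is a finite sum of elements of the spaces $E_n^1$. By the Hahn--Banach theorem there are such finite sums $v^j$, of zero average, with $|Xv^j-f|_*\to0$. By Lemma~\ref{lem:hardy},
\[
\sup_n\|\nabla(v^j_n-v^k_n)\|\le2|Xv^j-Xv^k|_* .
\]
By Lemma~\ref{lem:poincare}, each $v^j_n$ converges in $E_n^1$ to a limit $u_n$, and $(u_n)$ is a formal solution. It is decaying because the gradients converge uniformly in $n$.
\end{proof}

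\begin{theorem}\label{thm:estimate}
Let $\kappa=1$ if there is an irrational cone point. Otherwise suppose that the holonomy is Diophantine of exponent $\gamma\ne1/2$, and let $\kappa=\max\{1,\gamma+1/2\}$. Let $t\ge\kappa$ be an integer, and let $(u_n)$ be a decaying formal solution for $f\in H^t(M)$, with $u_0$ of zero average. Then $u=\sum_nu_n$ converges in $L^2(M)$, it solves $Xu=f$, and
\[
\|u\|_{\lfloor t-\kappa\rfloor}+|u|_{0,t-\kappa}+\|Yu\|_{t-1}\le C_t\|f\|_t .
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:hardy},
\begin{equation}\label{eq:gradient}
\sum_n(1+n^2)^{t-1}\|\nabla u_n\|^2\le C|f|_{0,t}^2 .
\end{equation}
Hence $g=\sum_nYu_n$ converges in $L^2(M)$, and $|g|_{0,t-1}\le C|f|_{0,t}$. Also $\sum_nXu_n=f$ in $L^2(M)$. Since $[X,Y]=0$, we have $Xg=Yf$ weakly.

We claim that
\begin{equation}\label{eq:g}
\|g\|_{t-1}\le C_t\|f\|_t ,
\end{equation}
for every integer $t\ge1$ and with no assumption on the cone angles. The case $t=1$ has just been proved. If $t\ge2$, then $Yf\in H^{t-1}(M)\subset H^1(M)$. By Theorem~\ref{thm:livsic}, the components of $g$ form a decaying formal solution for $Yf$. By induction on $t$ we get $\|Yg\|_{t-2}\le C\|Yf\|_{t-1}$. Since $Xg=Yf$, the claim follows from \eqref{eq:norms}.

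It remains to estimate $|u|_{0,t-\kappa}$. The component $u_0$ is controlled by Lemma~\ref{lem:poincare}(1) and \eqref{eq:gradient}.

Suppose that there is an irrational cone point, and put $j=t-1$. By \eqref{eq:comm} there are constants $c_k,c_k'$ such that
\[
X\Theta^j=\Theta^jX+\sum_{0\le k<j}\Theta^k(c_kX+c_k'Y).
\]
So $(\Theta^ju_n)$ is a formal solution for $\Theta^jf+\sum_{k<j}\Theta^k(c_kf+c_k'g)$. By \eqref{eq:g} this function has norm at most $C\|f\|_t$ in $H^1(M)$. Theorem~\ref{thm:cone} and \eqref{eq:gradient} now give
\[
\sum_{n\ne0}n^{2(t-1)}\|u_n\|^2\le C\|f\|_t^2 .
\]

In the Diophantine case we have $\|u_n\|\le Cd_n^{-1}\Lambda_{|n|}$, by Lemmas~\ref{lem:poincare} and~\ref{lem:hardy}. The sequence $\Lambda_k$ is non-increasing, so Lemma~\ref{lem:count} gives
\[
\sum_{2^j\le|n|<2^{j+1}}|n|^{2(t-\kappa)}\|u_n\|^2\le C2^{j(2t-1)}\Lambda_{2^j}^2
\le C\sum_{2^{j-1}<k\le2^j}k^{2t-2}\Lambda_k^2 .
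\]
We sum over $j\ge0$ and apply \eqref{eq:hardy}.

In both cases $|u|_{0,t-\kappa}\le C\|f\|_t$. Therefore $u\in L^2(M)$, with $Xu=f$ and $Yu=g$. The bound on $\|u\|_{\lfloor t-\kappa\rfloor}$ follows from \eqref{eq:norms} and \eqref{eq:g}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)--(3) and of their analogues in Theorem~\ref{thm:rational}(1)]
Put $t'=\lfloor t-\kappa\rfloor$.

(1) If $v\in H^{t+1}(M)$ has zero average, then Theorem~\ref{thm:estimate} gives $\|v\|_{t'}\le C\|Xv\|_t$. Let $F\in H^{-t'}(M)$ vanish on constants. The functional $Xv\mapsto-F(v)$ is then well defined on the subspace $XH^{t+1}(M)$ of $H^t(M)$, with norm at most $C\|F\|_{-t'}$. Any extension $U$ to $H^t(M)$ with the same norm is a solution.

(2) Condition (a) implies (c), together with the estimate, by Lemma~\ref{lem:obstruction} and Theorem~\ref{thm:estimate}. Clearly (c) implies (b). Condition (b) implies (a) by Theorem~\ref{thm:livsic} and Lemma~\ref{lem:obstruction}. By Corollary~\ref{cor:wm}, any two measurable solutions differ by a constant.

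(3) If $t\ge3$, then $Yf\in H^2(M)$ is bounded. By Theorems~\ref{thm:livsic} and~\ref{thm:estimate} there is a solution in $H^{t'}(M)$, and it differs from $u$ by a constant.
\end{proof}

\subsection{Invariant distributions}\label{ssec:inv}

We describe $\Ib$ by means of the Beurling transform, following the construction of Paternain, Salo and Uhlmann \cite{PSU} on smooth manifolds. Let
\[
\mathcal M_n^\pm=\{m\in E_n:\partial^\pm m=0\text{ weakly on }M\}.
\]
These are the spaces of square integrable foliated meromorphic and anti-meromorphic functions studied in \cite{FM}. By Lemma~\ref{lem:CR}, $\mathcal M^\pm_{n\pm1}$ is the orthogonal complement of the closed subspace $\partial^\mp E_n^1$ in $E_{n\pm1}$.

Given $h\in E_{n-1}$, let $\partial^+v$ be its orthogonal projection onto $\partial^+E_n^1$, and put $B_\uparrow h=-\partial^-v\in E_{n+1}$. Similarly, given $h\in E_{n+1}$ with projection $\partial^-v$ onto $\partial^-E_n^1$, put $B_\downarrow h=-\partial^+v\in E_{n-1}$. By Lemma~\ref{lem:CR} these are well-defined linear contractions.

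\begin{theorem}\label{thm:inv}
A sequence $D_n\in E_n$ satisfies \eqref{eq:invariance} if and only if
\begin{align*}
D_n&=B_\uparrow D_{n-2}+m_n\quad\text{with }m_n\in\mathcal M_n^+,\quad\text{for all }n\ge1,\\
D_n&=B_\downarrow D_{n+2}+m_n\quad\text{with }m_n\in\mathcal M_n^-,\quad\text{for all }n\le-2 .
\end{align*}
The parameters $D_{-1}\in E_{-1}$, $D_0\in E_0$ and $m_n$ are free. If only finitely many of them are non-zero, then $D\in\Ib$.

Choose an orthonormal basis of each parameter space, and consider the countably many distributions for which one parameter is a basis vector and all the others vanish. A function $f$ with $|f|_*<\infty$ lies in the kernel of these distributions if and only if it lies in the kernel of $\Ib$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:CR} and the definition of $B_\uparrow$, we have
\[
\ip{\partial^+v}{h}=-\ip{\partial^-v}{B_\uparrow h}\quad\text{for all }v\in E_n^1\text{ and }h\in E_{n-1}.
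\]
So condition \eqref{eq:invariance} at the index $n$ is equivalent to $D_{n+1}-B_\uparrow D_{n-1}\in\mathcal M^+_{n+1}$. In the same way it is equivalent to $D_{n-1}-B_\downarrow D_{n+1}\in\mathcal M^-_{n-1}$. Using the first form for $n\ge0$ and the second for $n\le-1$ gives the parametrization. Since $B_\uparrow$ and $B_\downarrow$ are contractions, $\sup_n\|D_n\|$ is at most the sum of the norms of the parameters.

Suppose that $f$ is in the kernel of the countable family. By the last bound, it is in the kernel of every distribution with finitely many non-zero parameters. Given $D\in\Ib$ and $K\ge2$, define $D^K$ by replacing $m_n$ with zero for $|n|>K$. Then $D^K_n=D_n$ for $|n|\le K$, and $\sup_n\|D^K_n\|\le\sup_n\|D_n\|$. Hence $D(f)=\lim_KD^K(f)=0$.
\end{proof}

Since $E_0$ is infinite dimensional, this completes the proofs of Theorem~\ref{thm:main} and of Theorem~\ref{thm:rational}(1).

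\subsection{Counterexamples}\label{ssec:examples}

\begin{proof}[Proof of Theorem~\ref{thm:rational}(2)]
Choose an integer $q\geq1$ such that $q\beta_p\in\Z$ for all $p\in\Sigma$, and let $n$ be a positive multiple of $q$. The $n$-th power of the holonomy is trivial on loops around cone points, so it defines a character of $H_1(S,\Z)$. On a fixed basis of $H_1(S,\Z)$, this character is within $Cd_n$ of the trivial one. Fix closed real $1$-forms dual to this basis and vanishing near $\Sigma$. Then the character has the form $c\mapsto\exp(i\int_c\omega)$, where $\omega$ is a linear combination of these forms with coefficients $O(d_n)$.

Fix a vector $\xi_0\in M$. If $\xi\in M$ is obtained from $\xi_0$ by parallel transport along a path $c$ followed by a rotation of angle $\theta$, put $v(\xi)=e^{in\theta}\exp(i\int_c\omega)$. By the choice of $\omega$ this does not depend on the path. It defines $v\in E_n$ with
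\[
|v|=1,\qquad Xv=i\omega(X)v,\qquad Yv=i\omega(Y)v .
\]
Consequently
\begin{equation}\label{eq:almost}
\|v\|_t\le C_tn^t,\qquad\|Xv\|_t+\|Yv\|_t\le C_tn^td_n\quad\text{for all }t\ge0 .
\end{equation}

The holonomy is not Diophantine, and $d_{qn}\le qd_n$. So there is an increasing sequence of multiples $n_j\ge2$ of $q$ with $d_{n_j}\le n_j^{-j}$. Let $v^j$ be the corresponding functions. By \eqref{eq:almost} the series
\[
g=\sum_jn_j^{-j/2}v^j,\qquad f=\sum_jXv^j
\]
converge in every $H^t(M)$.

The function $g$ has zero average. If $U\in H^{-t}(M)$ solved $XU=g$, we would have
\[
n_j^{-j/2}\vol(M)=|U(X\overline{v^j})|\le Cn_j^{t-j}\quad\text{for all }j,
\]
which is false for large $j$.

The function $f$ is a limit of smooth coboundaries, so it is in the kernel of all invariant distributions. The functions $v^j$, completed by zero at the other indices, form a decaying formal solution for $f$. If $u$ were an integrable solution, then Theorem~\ref{thm:livsic} and the uniqueness of decaying formal solutions would give $u_{n_j}=v^j$ for all $j$. This is impossible, because $|v^j|=1$ while $\|u_n\|_{L^1}\to0$ by the Riemann--Lebesgue lemma.
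\end{proof}

\begin{remark}\label{rem:gap}
Suppose that no cone point is irrational, and that an estimate $|v|_{0,t-\kappa}\le C\|Xv\|_t$ holds for smooth functions of zero average. Then \eqref{eq:almost} shows that the holonomy is Diophantine of exponent $\kappa$. If $\gamma_*$ is the infimum of the Diophantine exponents, the infimum of the possible losses $\kappa$ therefore lies between $\gamma_*$ and $\max\{1,\gamma_*+1/2\}$. We do not know its value when $\gamma_*>1/2$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
A closed geodesic in $S\setminus\Sigma$ has trivial holonomy. Its primitive periodic orbit therefore has a neighborhood in $M$ with coordinates $(x,y,\theta)\in(\R/L\Z)\times(-h,h)^2$, for some $0<h<1$, in which
\[
X=\cos\theta\,\partial_x+\sin\theta\,\partial_y,\qquad
Y=-\sin\theta\,\partial_x+\cos\theta\,\partial_y,\qquad\Theta=\partial_\theta .
\]
Fix a non-zero function $\Phi\in C_c^\infty(-h,h)$. By Corollary~\ref{cor:wm}, measurable solutions are unique up to constants, so in each case it suffices to examine one solution.

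(1) Let $\Psi$ be the $t$-th derivative of a non-zero function in $C_c^\infty(1,2)$. For large $j$ put $\eta_j=2^{-j}$ and
\[
u^j=j^{-1}\eta_j^{\,t-3/2}\,\Phi(y)\,\Psi(\theta/\eta_j).
\]
These functions have disjoint supports, of volume $O(\eta_j)$, on which $|\sin\theta|\le2\eta_j$. Since $Xu^j=\sin\theta\,\partial_yu^j$, we obtain
\[
\|u^j\|\asymp j^{-1}\eta_j^{\,t-1},\qquad\|u^j\|_{t-1}+\|Xu^j\|_t\le C/j .
\]
Hence $u=\sum_ju^j$ belongs to $H^{t-1}(M)$, and $f=Xu$ belongs to $H^t(M)$.

By the choice of $\Psi$ we have $|u^j|_{0,-t}\le C\eta_j^t\|u^j\|$. By H\"older's inequality, $|u^j|_{0,-s}\le C\eta_j^s\|u^j\|$ for $0\le s\le t$. Since $\|u^j\|^2=\ip{u}{u^j}\le|u|_{0,s}|u^j|_{0,-s}$, we find
\[
|u|_{0,s}\ge c\,j^{-1}\eta_j^{\,t-1-s}\quad\text{for all large }j .
\]
Thus $|u|_{0,s}=\infty$ for $t-1<s\le t$, and hence for every $s>t-1$.

(2) Let $\Psi\in C_c^\infty(-h,h)$ with $\Psi(0)=1$, and put
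\[
u=\frac{\Phi(y)\Psi(\theta)}{\sin\theta},\qquad f=\Phi'(y)\Psi(\theta)\in C_c^\infty(M).
\]
Then $Xu=f$ along every orbit that avoids the null set $\{\theta=0\}$, so $u$ is a measurable solution. It satisfies $\vol\{|u|>\lambda\}\le C/\lambda$, and it is not integrable.
\end{proof}

\end{document}
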